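\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cp}{\mathrm{cp}}

\title{Almost normal subgroups and\\ a quadratic bound in the Bergman--Lenstra theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a subgroup $H$ of a group $G$ meets each of its conjugates in index at most $k$. By a theorem of Schlichting (\emph{Arch. Math.}, 1980) and of Bergman and Lenstra (\emph{J. Algebra}, 1989), $H$ is then commensurable with a normal subgroup $N$. How close $N$ can be taken is understood for subsets and subspaces, where modularity is available. For subgroups of a non-abelian group it is not.

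We show that in every group $N$ can be chosen with $[H:H\cap N]\cdot[N:H\cap N]\le k^2$. This is optimal up to a constant factor. As a consequence, we obtain a polynomial form of P.~M.~Neumann's theorem: a finite group with commuting probability $\varepsilon$ has a subgroup $Z$ with $[G:Z]\cdot|[Z,Z]|\le\varepsilon^{-3}$. We also obtain a sharp entropy inequality for all finite primitive permutation groups. The proof carries the canonical shrunk subspace argument of Ivanyos, Mittal and Qiao from subspaces to probability distributions on a group. It does not use the classification of finite simple groups.
\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

\paragraph{Commensurable subgroups.}
Let $G$ be a group. We write $H^g=g^{-1}Hg$, and $g^G$ for the conjugacy class of $g$. For $A,B\le G$, the subgroup generated by the commutators $[a,b]$, $a\in A$, $b\in B$, is denoted by $[A,B]$. We call $A$ and $B$ \emph{commensurable} if $[A:A\cap B]$ and $[B:A\cap B]$ are finite.

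We study the quantitative side of two classical theorems.

\paragraph{The almost normal subgroup problem.}
Call $H\le G$ \emph{$k$-almost normal} if $[H:H\cap H^g]\le k$ for every $g\in G$. Equivalently, every orbit of $H$ on $G/H$ has size at most $k$. If $N$ is normal, then $H$ is $k$-almost normal with
\begin{equation}\label{eq:converse}
k=[H:H\cap N]\cdot[N:H\cap N],
\end{equation}
provided that this number is finite. Schlichting \cite{Sch80} and Bergman and Lenstra \cite{BL89} proved the qualitative converse: every almost normal subgroup is commensurable with a normal one. The problem is to decide how large the right-hand side of \eqref{eq:converse} must be in terms of $k$, and in particular whether a polynomial suffices.

Wagner \cite{Wag98} gave a general framework for results of this type, and Kazhdan and Polishchuk \cite{KP21} proved an effective version for subspaces. Very recently, Polishchuk and Ryan \cite{PR26} obtained the bound $2r-1$ for a single $r$-almost invariant orbit in a \emph{modular} lattice, extending a sharp theorem of Neumann on subsets. This covers subgroups of an abelian group with operators. Subgroup lattices of general groups are not modular, and for them we know of no earlier polynomial bound.

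\paragraph{The commuting probability problem.}
For a finite group $G$, let $\cp(G)$ be the probability that two independent uniform elements commute. P.~M.~Neumann \cite{Neu89} proved that if $\cp(G)\ge\varepsilon$, then $G$ has a subgroup $Z$ such that $[G:Z]$ and $|[Z,Z]|$ are bounded in terms of $\varepsilon$; see also \cite{Ebe15}. Again, the problem is whether the bounds can be polynomial.

The proofs we know rely on B.~H.~Neumann's theorem \cite{Neu54} that a group with conjugacy classes of size at most $k$ has a derived subgroup of bounded order. Guralnick and Mar\'oti \cite{GM11} proved the bound $k^{(7+\log_2k)/2}$ for it, and no polynomial bound holds (Example~\ref{ex:intro}). For class-two groups of exponent $p$, the polynomial statement is essentially the linear bound for the slice rank of a trilinear form in terms of its analytic rank, proved in \cite{AKZ21,CM21}.

\paragraph{Motivations of our approach.}
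Ivanyos, Mittal and Qiao \cite{IMQ22} showed that a non-trivial irreducible complex matrix Lie algebra $\mathcal B$ has no shrunk subspace. Their argument has three steps. The function $U\mapsto\dim U-\dim\mathcal B(U)$ is supermodular. Hence it has a canonical maximizer. Being canonical, this maximizer is fixed by all symmetries of $\mathcal B$.

For an almost normal subgroup $H$ of a finite group, the natural function to try is
\begin{equation}\label{eq:naive}
K\longmapsto \E_{g\in G}\log|K\cap H^g|-\alpha\log|K|,\qquad 0<\alpha<1 .
\end{equation}
A canonical maximizer would be normal and close to $H$. The first item below shows what goes wrong.

\begin{example}\label{ex:intro}
\begin{enumerate}
\item Let $G$ be dihedral of order $2q$, with $q$ an odd prime, and let $H=1$. Two subgroups of order $2$ meet trivially and generate $G$. So \eqref{eq:naive} is not supermodular, and the failure is unbounded as $q$ grows.
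\item Let $G$ be the free group of class two and odd prime exponent $p$ on $r$ generators. Its conjugacy classes have size at most $p^{r-1}$, whereas $|[G,G]|=p^{r(r-1)/2}$.
\end{enumerate}
\end{example}

We repair the first step by replacing subgroups with random variables. The join becomes a product of independent variables, and the intersection becomes a conditioning on that product. The resulting function is supermodular because the family $\{H^g\}$ is closed under conjugation.

\paragraph{Overview of the main results.}
\begin{itemize}
\item We solve the almost normal subgroup problem for all groups, with the optimal exponent.
\item We solve the commuting probability problem, in the form stated above, with the bound $\varepsilon^{-3}$.
\item We prove the underlying entropy inequality, and specialize it to primitive permutation groups.
\end{itemize}

\subsection{Our results}

The standard facts about entropy and groups that we need are stated in Appendices~\ref{app:entropy} and~\ref{app:groups}.

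\paragraph{Almost normal subgroups.}
The following is our main theorem. The group $G$ is arbitrary.

\begin{theorem}\label{thm:main}
Let $H$ be a $k$-almost normal subgroup of $G$, and let $0<\alpha<1$. Then $G$ has a normal subgroup $N$ with
\[
[H:H\cap N]^{1-\alpha}\cdot[N:H\cap N]^{\alpha}\le k .
\]
In particular, $G$ has a normal subgroup $N$ with $[H:H\cap N]\cdot[N:H\cap N]\le k^2$.
\end{theorem}

The bound $k^2$ cannot be replaced by anything smaller than $k^2/60$ for infinitely many $k$, even in finite groups (Example~\ref{ex:sharp}).

\paragraph{Conjugacy classes and commuting probability.}
For a finite group $G$, let $\gamma(G)=\exp(\E_{g\in G}\log|g^G|)$ be the geometric mean of the class sizes of its elements.

\begin{theorem}\label{thm:neumann}
\begin{enumerate}
\item If every conjugacy class of a group $G$ has size at most $k$, then $G$ has a normal subgroup $Z$ with $[G:Z]\cdot|[Z,G]|\le k^2$. If $G$ is finite, the same holds with $\gamma(G)$ in place of $k$.
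\item Every finite group $G$ has a subgroup $Z$ with $[G:Z]\cdot|[Z,Z]|\le\cp(G)^{-3}$.
\end{enumerate}
\end{theorem}

Conversely, every subgroup $Z$ satisfies $\cp(G)\ge [G:Z]^{-2}|[Z,Z]|^{-1}$. So $1/\cp(G)$ and $\min_Z[G:Z]\cdot|[Z,Z]|$ are polynomially equivalent. Unlike in \cite{Neu89}, the subgroup that we produce in part (2) need not be normal.

\paragraph{An entropy inequality.}
Both theorems come from one statement about finite groups. We write $\Ent$ for Shannon entropy. For a $G$-valued random variable $X$ and $H\le G$, we regard the left coset $XH$ as a random element of $G/H$.

\begin{theorem}\label{thm:entropy}
Let $G$ be a finite group, let $\mu$ be a conjugation-invariant probability distribution on the subgroups of $G$, and let $0<\alpha<1$. Then there is a normal subgroup $N$ such that every $G$-valued random variable $X$ satisfies
\[
(1-\alpha)\Ent(X)-\E_{H\sim\mu}\Ent(XH)\ \le\ (1-\alpha)\log|N|-\E_{H\sim\mu}\log[N:N\cap H].
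\]
Equality holds when $X$ is uniform on $N$. Moreover, $N$ can be chosen invariant under every automorphism of $G$ that preserves $\mu$.
\end{theorem}

A transitive permutation group is \emph{quasiprimitive} if each of its non-trivial normal subgroups is transitive. Every primitive group is quasiprimitive.

\begin{theorem}\label{thm:primitive}
Let $G$ be a quasiprimitive group on a finite set $\Omega$ of size $n\ge2$. Then every $G$-valued random variable $X$ satisfies
\[
\frac1n\sum_{\omega\in\Omega}\Ent(X\omega)\ \ge\ \frac{\log n}{\log|G|}\,\Ent(X).
\]
Consequently, a point stabilizer $H$ has an orbit of size at least $|H|^{\log n/\log|G|}\ge\min(n,|H|)^{1/2}$.
\end{theorem}

The constant is attained by the uniform distribution on $G$. For $G=S_n$, the inequality is a theorem of Bristiel and Caputo \cite{BC24}, which answered a question on permanents going back to Carlen, Lieb and Loss \cite{CLL06}.

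\paragraph{Sources of the techniques.}
The plan of Section~\ref{sec:canonical} follows \cite[Section 2]{IMQ22}. Related uses of canonical extremizers are the measuring argument of Chermak and Delgado \cite{CD89} and the submodularity lemma of \cite{ABRS18}.

Theorem~\ref{thm:entropy} is an inequality of Brascamp--Lieb type. That extremizers are closed under convolution goes back to Ball; see \cite{BCCT08}. For quotients of a finite group by normal subgroups, the method is known to yield subgroups as extremizers; see \cite{BJ22}. Lemma~\ref{lem:super} is also close in form to the fibring inequality of \cite{GGMT25}. What we add is that the subgroups $H$ need not be normal, as long as their \emph{distribution} is invariant under conjugation, and that the extremizer is then normal.

In the proof of Theorem~\ref{thm:neumann}~(2) we pass to the centralizer of a random element. This adapts a step in Lampert's proof \cite{Lam24} of the slice rank bound.

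\subsection{Open questions}

We leave two questions. First, can the subgroup in Theorem~\ref{thm:neumann}~(2) be made normal while keeping a polynomial bound? Second, Wagner's form of the theorem \cite{Wag98} applies to any uniformly commensurable family of subgroups, and produces a subgroup invariant under the automorphisms that preserve the family. Our method needs the family to be closed under conjugation. Does a polynomial bound hold without this assumption?

\paragraph{The structure of the paper.}
Section~\ref{sec:canonical} constructs the canonical subgroup and proves Theorem~\ref{thm:entropy}. Sections~\ref{sec:almost}, \ref{sec:commuting} and~\ref{sec:primitive} contain the proofs of Theorems~\ref{thm:main}, \ref{thm:neumann} and~\ref{thm:primitive}, respectively.

\section{On extremal distributions on finite groups}\label{sec:canonical}

Throughout this section, $G$, $\mu$ and $\alpha$ are as in Theorem~\ref{thm:entropy}. For a $G$-valued random variable $X$, put
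\[
\Phi(X)=(1-\alpha)\Ent(X)-\E_{H\sim\mu}\Ent(XH).
\]
This is a continuous function of the law of $X$, and $\Phi(gX)=\Phi(X)$ for all $g\in G$. If $U_K$ is uniform on a subgroup $K$, then $U_KH$ is uniform on $[K:K\cap H]$ cosets. Therefore
\begin{equation}\label{eq:subgroup}
\Phi(U_K)=(1-\alpha)\log|K|-\E_{H\sim\mu}\log[K:K\cap H],
\end{equation}
so $\Phi$ extends the function \eqref{eq:naive}. For a second random variable $W$ with finitely many values, we put
\[
\Phi(X\mid W)=\sum_w\Pr[W=w]\,\Phi(X\mid W=w)=(1-\alpha)\Ent(X\mid W)-\E_{H\sim\mu}\Ent(XH\mid W).
\]

\subsection{Supermodularity}

Suppose that $X$ and $Y$ are independent and uniform on subgroups $K_1$ and $K_2$. Then $YX$ is uniform on the set $K_2K_1$. Given $YX$, the variable $X$ is uniform on a coset of $K_1\cap K_2$. The next lemma is thus a form of supermodularity.

\begin{lemma}\label{lem:super}
If $X$ and $Y$ are independent $G$-valued random variables, then
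\[
\Phi(YX)+\Phi(X\mid YX)\ \ge\ \Phi(X)+\Phi(Y).
\]
\end{lemma}

\begin{proof}
The pairs $(X,YX)$ and $(X,Y)$ determine each other. By the chain rule and independence,
\begin{equation}\label{eq:modular}
\Ent(YX)+\Ent(X\mid YX)=\Ent(X)+\Ent(Y).
\end{equation}
Now fix a subgroup $H$. The coset $YXH$ is a function of $YX$, so
\begin{align*}
\Ent(YXH)+\Ent(XH\mid YX)
&\le \Ent(YXH)+\Ent(XH\mid YXH)\\
&=\Ent(XH)+\Ent(YXH\mid XH).
\end{align*}
Since $Y$ is independent of $X$, the law of $YXH$ given $XH=xH$ is the law of $YxH$. For $y,y'\in G$, we have $yxH=y'xH$ if and only if $y$ and $y'$ lie in the same left coset of $xHx^{-1}$. It follows that
\[
\Ent(YXH\mid XH)=\sum_{x\in G}\Pr[X=x]\ \Ent\big(Y\,(xHx^{-1})\big).
\]
We average over $H\sim\mu$. For each fixed $x$, the subgroup $xHx^{-1}$ again has law $\mu$. So the average of the last expression is $\E_{H\sim\mu}\Ent(YH)$, and we obtain
\begin{equation}\label{eq:submodular}
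\E_{H\sim\mu}\big[\Ent(YXH)+\Ent(XH\mid YX)\big]\le\E_{H\sim\mu}\big[\Ent(XH)+\Ent(YH)\big].
\end{equation}
The lemma follows on multiplying \eqref{eq:modular} by $1-\alpha$ and subtracting \eqref{eq:submodular}.
\end{proof}

\subsection{Canonical subgroups}

By compactness, $\Phi$ attains a maximum $m$. We call $X$ a \emph{maximizer} if $\Phi(X)=m$.

\begin{proposition}\label{prop:canonical}
There is a subgroup $N\le G$ such that $U_N$ is a maximizer, and such that every maximizer $Y$ with $1\in\supp(Y)$ satisfies $\supp(Y)\subseteq N$.
\end{proposition}

\begin{proof}
The laws of maximizers form a non-empty compact set. Let $X$ be a maximizer of the largest entropy. After a left translation, we may assume that $1\in\supp(X)$. Let
\[
N=\{g\in G: gX\text{ and }X\text{ have the same law}\},
\]
which is a subgroup.

Let $Y$ be a maximizer with $1\in\supp(Y)$, taken independent of $X$. By Lemma~\ref{lem:super}, $\Phi(YX)+\Phi(X\mid YX)\ge2m$. Both terms are at most $m$, the second because it is an average of values of $\Phi$. Hence $YX$ is a maximizer. By the choice of $X$,
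\[
\Ent(YX)\le\Ent(X)=\Ent(YX\mid Y).
\]
This forces $YX$ and $Y$ to be independent. So the law of $yX$ is the same for all $y\in\supp(Y)$. Comparing with $y=1$ gives $\supp(Y)\subseteq N$.

Finally, take $Y$ to be a copy of $X$. We find that the law of $X$ is supported on $N$. It is also invariant under left multiplication by $N$, so it is uniform on $N$.
\end{proof}

We call $N$ the \emph{canonical subgroup} of $(\mu,\alpha)$.

\begin{proposition}\label{prop:invariant}
If $\sigma\in\Aut(G)$ preserves $\mu$, then $\sigma(N)=N$. In particular, $N$ is normal in $G$.
\end{proposition}

\begin{proof}
For every $X$ and $H$ we have $\Ent(\sigma(X))=\Ent(X)$ and $\Ent(\sigma(X)H)=\Ent(X\sigma^{-1}(H))$. Hence $\Phi(\sigma(X))=\Phi(X)$. So $U_{\sigma(N)}$ is a maximizer, and Proposition~\ref{prop:canonical} gives $\sigma(N)\subseteq N$. The two subgroups have the same order, so they are equal. Inner automorphisms preserve $\mu$ by assumption.
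\end{proof}

Theorem~\ref{thm:entropy} follows from Propositions~\ref{prop:canonical} and~\ref{prop:invariant}, together with \eqref{eq:subgroup}.

\section{Almost normal subgroups}\label{sec:almost}

In this section we prove Theorem~\ref{thm:main}. We first treat finite groups with operators, and then reduce the general case to that one without any loss in the bound.

For commensurable subgroups $A$ and $B$, put
\[
\delta(A,B)=\log[A:A\cap B],\qquad d_\alpha(A,B)=(1-\alpha)\,\delta(A,B)+\alpha\,\delta(B,A).
\]
Theorem~\ref{thm:main} asks for a normal subgroup $N$ with $d_\alpha(H,N)\le\log k$. Note that
\[
[A:A\cap C]\le[A:A\cap B]\cdot[A\cap B:A\cap B\cap C]\le[A:A\cap B]\cdot[B:B\cap C].
\]
So $\delta$ satisfies the triangle inequality, and hence so does $d_\alpha$.

\subsection{Finite groups}

\begin{proposition}\label{prop:finite}
Let $M$ be a finite group, let $\Inn(M)\le\Gamma\le\Aut(M)$, and let $H\le M$. Then $M$ has a $\Gamma$-invariant subgroup $N$ with
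\[
d_\alpha(H,N)\le\E_{\sigma\in\Gamma}\,\delta(H,\sigma(H)).
\]
\end{proposition}

\begin{proof}
Let $\mu$ be the law of $\sigma(H)$ for a uniform $\sigma\in\Gamma$. It is $\Gamma$-invariant, and in particular conjugation-invariant. Let $N$ be given by Theorem~\ref{thm:entropy}. Then $N$ is $\Gamma$-invariant, so $\delta(N,\sigma(H))=\delta(N,H)$ for all $\sigma\in\Gamma$. Taking $X=U_H$ in that theorem gives
\[
(1-\alpha)\log|H|-\E_{\sigma}\,\delta(H,\sigma(H))\le(1-\alpha)\log|N|-\delta(N,H).
\]
Substituting $\log|H|-\log|N|=\delta(H,N)-\delta(N,H)$ yields the claim.
\end{proof}

\subsection{Arbitrary groups}

In an infinite group, $H$ may have infinitely many conjugates, and there may be no invariant way to average over them. We modify $H$ in two steps so that only finitely many conjugates remain. The constant $k$ improves by enough to pay for both steps.

\begin{lemma}\label{lem:reduce}
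Let $H$ be a $k$-almost normal subgroup of $G$. Then there are subgroups $L\le H_2\le M$ of $G$, and positive integers $a,b$, such that:
\begin{enumerate}
\item $L$ and $M$ are normal in $G$, and $M/L$ is finite;
\item $[H:H\cap H_2]\le a$ and $[H_2:H\cap H_2]\le b$;
\item $[H_2:H_2\cap H_2^g]\le k/(ab)$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Shrinking $H$.}
By Fact~\ref{fact:BL}, $H$ is commensurable with a normal subgroup $N_0$. Let $\Delta/N_0$ be the normal subgroup of $G/N_0$ formed by the elements with finitely many conjugates. Put $H_1=H\cap\Delta$. It contains $H\cap N_0$, so $a=[H:H_1]$ is finite.

The group $H_1N_0/N_0$ is finite and lies in $\Delta/N_0$. By Fact~\ref{fact:dicman}, its normal closure $M/N_0$ in $G/N_0$ is finite. We have $M\le\Delta$, so $H\cap M=H_1$. Also, $H_1$ has finite index in $M$.

\emph{Enlarging $H_1$.}
Let $\mathcal L$ be the set of finite-index subgroups of $M$ that are normal in $G$. Choose $L\in\mathcal L$ so that $[H_1L:H_1]$ is as small as possible. Put
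\[
H_2=H_1L,\qquad K=H_1\cap L,\qquad b=[H_2:H_1]=[L:K].
\]
Properties (1) and (2) hold. We record that
\begin{equation}\label{eq:infinite}
\text{if $K\le Q\lneq L$, then the normalizer $N_G(Q)$ has infinite index in $G$.}
\end{equation}
Otherwise $Q$ has finitely many conjugates, and their intersection $L'$ belongs to $\mathcal L$. Since $L'\le L$, the choice of $L$ gives $H_1L'=H_1L$. Intersecting with $L$ gives $KL'=L$. This is impossible, as $KL'\le Q$.

\emph{Generic conjugates.}
Call $g\in G$ \emph{generic} if
\[
\text{(i)}\ \ H\cap H^g\le M,\qquad\text{and}\qquad\text{(ii)}\ \ KK^g=L.
\]
We show that the non-generic elements lie in finitely many cosets of subgroups of infinite index.

Suppose that (i) fails. Then $h=g^{-1}h'g$ for some $h,h'\in H$ with $h\notin M$. As $H\cap\Delta\le M$, we have $h\notin\Delta$, and so $h'\notin\Delta$. The image of $H$ in $G/N_0$ is finite, so there are finitely many possibilities for the pair $(hN_0,h'N_0)$. For each pair, $g$ is confined to one coset of the centralizer in $G$ of $h'N_0$. This centralizer has infinite index.

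Suppose that (ii) fails. Let $K_0$ be the intersection of the $L$-conjugates of $K$. It is normal and of finite index in $L$. Since $K_0\le K$, the subgroup $Q'=K_0K^g$ is proper in $L$. Then $Q=gQ'g^{-1}$ is a proper subgroup of $L$ containing $K$. Only finitely many subgroups of $L$ contain $K_0$, so there are finitely many possibilities for $(Q,Q')$. For each of them, the condition $Q^g=Q'$ confines $g$ to one coset of $N_G(Q)$. This subgroup has infinite index by \eqref{eq:infinite}.

\emph{Proof of (3).}
Let $G_0$ be the kernel of the conjugation action of $G$ on $M/L$. It has finite index, and $H_2^g$ depends only on the coset $G_0g$. By Fact~\ref{fact:cover}, every coset of $G_0$ contains a generic element. So it suffices to prove (3) for generic $g$.

Put $D=H\cap H^g$. By (i), $D=H_1\cap H_1^g$. On the one hand,
\[
[H_2:D]=b\cdot[H_1:D]=\frac ba\,[H:D]\le\frac{bk}a .
\]
On the other hand, $L\le H_2\cap H_2^g$ and $L\cap D=K\cap K^g$. By (ii), $[K:K\cap K^g]=[L:K^g]=b$, and so $[L:K\cap K^g]=b^2$. Therefore
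\[
[H_2:D]=[H_2:H_2\cap H_2^g]\cdot[H_2\cap H_2^g:D]\ \ge\ [H_2:H_2\cap H_2^g]\cdot b^2 .
\]
Comparing the two bounds gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L,H_2,M,a,b$ from Lemma~\ref{lem:reduce}. Let $\Gamma$ be the group of automorphisms of $M/L$ induced by conjugation in $G$. It contains $\Inn(M/L)$. Proposition~\ref{prop:finite}, applied to $H_2/L$, gives a normal subgroup $N$ of $G$ with $L\le N\le M$ and
\[
d_\alpha(H_2,N)\le\log\frac{k}{ab}.
\]
By property (2), $d_\alpha(H,H_2)\le(1-\alpha)\log a+\alpha\log b\le\log(ab)$. The triangle inequality gives $d_\alpha(H,N)\le\log k$. The last assertion of the theorem is the case $\alpha=1/2$.
\end{proof}

\subsection{Optimality}

\begin{example}\label{ex:sharp}
Let $r\ge2$ and $\Omega=\F_2^r\setminus\{0\}$. Let $T=A_5$, and let $G=T^\Omega\rtimes\GL(r,\F_2)$. Let $A\subseteq\Omega$ be the complement of a hyperplane, so that $|A|=2^{r-1}$, and put $H=T^A$.

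The conjugates of $H$ are the subgroups $T^{A'}$, where $A'$ is the complement of a hyperplane. If $A'\ne A$, then $|A\setminus A'|=2^{r-2}$. So $H$ is $k$-almost normal with $k=60^{2^{r-2}}$.

The subgroup $T^\Omega$ is minimal normal in $G$ and has trivial centralizer. Hence a normal subgroup $N$ is either trivial or contains $T^\Omega$. In the first case, $[H:H\cap N]=k^2$. In the second case, $[N:H\cap N]\ge60^{2^{r-1}-1}=k^2/60$.
\end{example}

\section{Conjugacy classes and commuting probability}\label{sec:commuting}

In this section we prove Theorem~\ref{thm:neumann}. The link with Section~\ref{sec:almost} is that $G$ has small conjugacy classes exactly when the diagonal is almost normal in $G\times G$.

\begin{proof}[Proof of Theorem~\ref{thm:neumann}~(1)]
Let $H=\{(x,x):x\in G\}\le G\times G$. An element $(x,x)$ lies in $H^{(g,h)}$ if and only if $gxg^{-1}=hxh^{-1}$, that is, if and only if $x$ commutes with $h^{-1}g$. Thus
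\[
[H:H\cap H^{(g,h)}]=|(h^{-1}g)^G|.
\]
If all classes have size at most $k$, then Theorem~\ref{thm:main} gives a normal subgroup $N$ of $G\times G$ with
\[
[H:H\cap N]\cdot[N:H\cap N]\le k^2 .
\]
If $G$ is finite, then Proposition~\ref{prop:finite}, with $\Gamma=\Inn(G\times G)$ and $\alpha=1/2$, gives the same with $\gamma(G)$ in place of $k$.

Let $Z=\{z\in G:(z,z)\in N\}$. This is a normal subgroup of $G$, and $[G:Z]=[H:H\cap N]$. For $z\in Z$ and $g\in G$, we have $([z,g],1)=[(z,z),(g,1)]\in N$. So $[Z,G]\times1$ is a subgroup of $N$. It meets $H$ trivially, and therefore $|[Z,G]|\le[N:H\cap N]$.
\end{proof}

The number $1/\cp(G)$ is the harmonic mean of the class sizes, which can be far smaller than $\gamma(G)$. The next lemma closes this gap on a large subgroup.

\begin{lemma}\label{lem:centralizer}
Every finite group $G$ has a subgroup $C$ with $[G:C]\cdot\gamma(C)^2\le\cp(G)^{-3}$.
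\end{lemma}

\begin{proof}
Put $\varepsilon=\cp(G)$, and let $(x,y)$ be uniform on the $\varepsilon|G|^2$ commuting pairs. For $g\in G$,
\[
\Pr[x=g]=\frac{|C_G(g)|}{\varepsilon|G|^2}=\frac1{\varepsilon\,|G|\,|g^G|}.
\]
Hence $\E|x^G|=1/\varepsilon$, and Jensen's inequality gives $\E\log|x^G|\le\log(1/\varepsilon)$. By symmetry the same holds for $y$. So
\[
\E\big[\log|y^G|+2\log|x^G|\big]\le3\log(1/\varepsilon).
\]
Given $y$, the element $x$ is uniform on $C_G(y)$. Thus there is a value of $y$ for which $C=C_G(y)$ satisfies
\[
\log[G:C]+2\,\E_{x\in C}\log|x^G|\le3\log(1/\varepsilon).
\]
Since $|x^C|\le|x^G|$ for $x\in C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neumann}~(2)]
Take $C$ from Lemma~\ref{lem:centralizer}, and apply part (1) to $C$. We obtain $Z\le C$ with $[C:Z]\cdot|[Z,C]|\le\gamma(C)^2$. Then
\[
[G:Z]\cdot|[Z,Z]|\le[G:C]\cdot\gamma(C)^2\le\cp(G)^{-3}.\qedhere
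\]
\end{proof}

\begin{remark}
Here is the proof of the converse stated in the introduction. Two uniform elements of $G$ both lie in $Z$ with probability $[G:Z]^{-2}$. Moreover $\cp(Z)\ge|[Z,Z]|^{-1}$, because each conjugacy class of $Z$ lies in a coset of $[Z,Z]$.
\end{remark}

\section{Primitive permutation groups}\label{sec:primitive}

In a quasiprimitive group there are essentially two candidates for the canonical subgroup. We choose $\alpha$ so that neither gives a positive value of $\Phi$.

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
Let $H$ be a point stabilizer, so that $|G|=n|H|$. If $H=1$, then $\Ent(X\omega)=\Ent(X)$ for all $\omega$, and there is nothing to prove. Otherwise, define $\alpha\in(0,1)$ by $1-\alpha=\log n/\log|G|$.

Let $\mu$ be the law of the stabilizer $G_\omega$ of a uniform point $\omega$. It is conjugation-invariant, and $\Ent(XG_\omega)=\Ent(X\omega)$. Let $N$ be given by Theorem~\ref{thm:entropy}. If $N=1$, then the right-hand side in that theorem is $0$. If $N\ne1$, then $N$ is transitive, and the right-hand side is $(1-\alpha)\log|N|-\log n\le0$. In both cases the entropy inequality follows.

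Now take $X$ uniform on $H$. Then $X\omega$ is uniform on the orbit $H\omega$, so
\[
\frac1n\sum_{\omega\in\Omega}\log|H\omega|\ \ge\ \frac{\log n\cdot\log|H|}{\log n+\log|H|}\ \ge\ \frac12\min(\log n,\log|H|).
\]
Some orbit is at least as large as this geometric mean.
\end{proof}

\appendix

\section{Basic notions for entropy}\label{app:entropy}

All random variables take finitely many values, and $\supp(A)$ is the set of values that $A$ takes with positive probability. The entropy of $A$ is $\Ent(A)=-\sum_a\Pr[A=a]\log\Pr[A=a]$. The conditional entropy $\Ent(A\mid B)$ is the average over $b$ of the entropy of $A$ given $B=b$. We use the following facts; see \cite[Chapter 2]{CT06}.
\begin{enumerate}
\item The chain rule: $\Ent(A,B)=\Ent(B)+\Ent(A\mid B)$.
\item For every function $f$, we have $\Ent(A\mid B)\le\Ent(A\mid f(B))$.
\item We have $\Ent(A\mid B)\le\Ent(A)$, with equality if and only if $A$ and $B$ are independent.
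\end{enumerate}

\section{Some results about infinite groups}\label{app:groups}

The following results are used only in Lemma~\ref{lem:reduce}. In particular, the proofs for finite groups do not depend on them.

\begin{fact}[Schlichting \cite{Sch80}, Bergman--Lenstra \cite{BL89}]\label{fact:BL}
If $H\le G$ and the indices $[H:H\cap H^g]$, $g\in G$, are bounded, then $H$ is commensurable with a normal subgroup of $G$.
\end{fact}

\begin{fact}[Dicman's lemma; see \cite{Rob96}]\label{fact:dicman}
A finite set of elements of finite order that is closed under conjugation generates a finite normal subgroup.
\end{fact}

\begin{fact}[B.~H.~Neumann \cite{Neu54}]\label{fact:cover}
A group is not the union of finitely many cosets of subgroups of infinite index. Consequently, no coset of a subgroup of finite index is contained in such a union.
\end{fact}

The second sentence of Fact~\ref{fact:cover} follows from the first, because finitely many translates of such a coset cover the group.

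\end{document}
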